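\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,geometry}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\ft}{\mathbb{F}_2}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xb}{\overline{X}}
\newcommand{\db}{\overline{d}}
\numberwithin{equation}{section}

\title{Strict polynomial functors, lattice paths and the May spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Steenrod algebra, May spectral sequence, strict polynomial functor, polynomial filtration, standard monomial, Motzkin path.}
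\subjclass[2020]{Primary 55T15, 55S10; Secondary 20G10}

\begin{document}

\begin{abstract}
The $E_2$-term of the May spectral sequence at the prime $2$ is determined by giving May's complex a filtration whose subquotients are values of strict polynomial functors.

This proves May's 1964 conjecture on the generators of this algebra, and Lin's conjecture that it has no nilpotent elements. An additive basis is given in terms of lattice paths, and the algebra is identified with an explicit ring of functions on triangular matrices of square zero.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of the mod $2$ Steenrod algebra $\mathscr{A}$ is the input to the Adams spectral sequence for the stable homotopy groups of spheres. The classical way to calculate it is the May spectral sequence, which arises from the powers of the augmentation ideal of $\mathscr{A}$. May \cite{May64,May66} showed that its $E_2$-term is the homology $H(X)$ of the differential algebra
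\[
X:=\ft[R_{ij}\mid 0\le i<j],\qquad dR_{ij}=\sum_{i<k<j}R_{ik}R_{kj}
\]
(see also \cite[Section 3.2]{Rav}). The generator $R_{ij}$, often written $h_{j-i,i}$, has internal degree $2^j-2^i$. Setting $R_{ij}=0$ for $i\ge j$ gives a triangular matrix $R$ with $dR=R^2$.

There are two known families of classes in $H(X)$. The first is given by the squares $b_{ij}:=[R_{ij}^2]$. For the second, let $S=\{s_1<\dots<s_m\}$ and $T=\{t_1<\dots<t_m\}$ be disjoint, non-empty sets whose union is an interval of $\nat$. Then the minor $\det(R_{st})_{s\in S,t\in T}$ is a cycle, with class denoted $h_{S,T}$. Call $(S,T)$ \emph{irreducible} if $s_1<t_1$ and $s_{r+1}<t_r$ for $1\le r<m$. The irreducible pairs give May's classes $h_i$, $h_i(1)$, $h_i(1,2)$, $h_i(1,3),\dots$, here in the determinantal form used by Lin \cite{Lin}.

In his thesis \cite[II.5]{May64}, May conjectured that these classes account for all the indecomposables of $H(X)$. Calculations in a range were made by May and by Tangora \cite{Tan}. More recently, Lin \cite{Lin} conjectured a full set of relations, and that $H(X)$ has no non-zero nilpotent elements. He verified these statements, and May's, for the subalgebra involving the $R_{ij}$ with $j\le 7$. To the author's knowledge, the general case has remained open.

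\begin{THM}\label{THM:gen}
(Theorem \ref{thm:gen}.)
May's conjecture holds: the classes $b_{ij}$ with $j-i\ge2$ and the classes $h_{S,T}$ with $(S,T)$ irreducible form a minimal set of generators of the algebra $H(X)$.
\end{THM}

The strategy resembles that of Powell's work \cite{Pow} on the Peterson hit problem. There, the symmetric powers are filtered so that the subquotients are strict polynomial functors and the Steenrod operations act through that more rigid structure. The same is done here for May's differential. The algebra $X$ is given a filtration whose subquotients are tensor products of symmetric and exterior powers, evaluated on a two-dimensional acyclic complex. Their homology is then read off from the filtration of symmetric powers by exterior powers and Frobenius twists. The representation stability theorems of \cite{Pow} are not required.

The subquotients are indexed by chains $p_1\le\dots\le p_N$ of Motzkin paths. Such a chain is \emph{even} if each horizontal step above the axis is used by an even number of its paths (see Definition \ref{defn:chain}). Define the \emph{height} of $R_{ij}$ to be $j-i$.

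\begin{THM}\label{THM:basis}
(Theorem \ref{thm:basis}.)
The algebra $H(X)$ has a basis indexed by the even chains. The degree and the height of a non-zero homogeneous class have the same parity.
\end{THM}

The filtration is multiplicative, which leads to a description of all the relations:

\begin{THM}\label{THM:red}
(Corollaries \ref{cor:reduced} and \ref{cor:functions}.)
The algebra $H(X)$ has no non-zero nilpotent elements. A cycle of $X$ is a boundary if and only if it vanishes on all strictly upper triangular matrices of square zero over $\overline{\mathbb{F}}_2$.
\end{THM}

Together, Theorems \ref{THM:gen} and \ref{THM:red} identify the $E_2$-term with the ring of functions on such matrices generated by the squares of the entries and the minors above. Whether Lin's particular list of relations is complete is not considered here.

Theorem \ref{THM:gen} cannot be read off from the basis (see Remark \ref{rem:diamond}). It is deduced from the parity statement of Theorem \ref{THM:basis} by a reflection argument. After killing $R_{i,i+1}$, the indices $i$ and $i+1$ can be exchanged, and this is used to lower the height. The idea is in the spirit of Demazure's proof of Bott's theorem \cite{Dem}; the step that makes it compatible with products relies on the polynomial filtration of $S^2$.

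\bigskip
{\bf Organization of the paper:}
Section \ref{sect:complex} introduces the gradings and the minors. The filtration is constructed in Section \ref{sect:filt} and applied in Section \ref{sect:additive} to prove Theorems \ref{THM:basis} and \ref{THM:red}. Section \ref{sect:reflect} sets up the reflections, and Section \ref{sect:gen} proves May's conjecture. Apart from May's identification of the $E_2$-term, the only substantial result quoted is the straightening law for maximal minors.

\begin{nota}
Throughout, $\nat$ is the set of non-negative integers and $[a,b]:=\{a,\dots,b\}$. Algebras and tensor products are over $\ft$, so there are no signs.
\end{nota}

\section{May's complex}\label{sect:complex}

This section fixes the gradings and expresses the minors of $R$ as maximal minors of a larger matrix.

\subsection{Gradings and symmetries}

\begin{nota}\
\begin{enumerate}
\item The generator $R_{ij}$ has \emph{degree} $1$ and \emph{weight} $\eps_i-\eps_j\in\bigoplus_{k\in\nat}\mathbb{Z}\eps_k$.
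\item The \emph{height} of a weight $\nu=\sum\nu_k\eps_k$ is $\hgt(\nu):=-\sum k\nu_k$.
\item $X_{[a,b]}\subset X$ is the differential subalgebra generated by the $R_{ij}$ with $a\le i<j\le b$, and $X_n:=X_{[0,n]}$.
\end{enumerate}
\end{nota}

The differential preserves the weight and raises the degree by one. The largest index occurring in a monomial has negative coefficient in its weight. Hence a weight space of $X$ whose weight is supported in $[0,n]$ lies in $X_n$; it is finite-dimensional, since the degree is at most the height. It therefore suffices to study each $X_n$. From now on, $R$ has rows and columns indexed by $[0,n]$.

Translation of indices gives $X_{[a,b]}\cong X_{b-a}$, and $X_n$ has the \emph{reversal} automorphism $R_{ij}\mapsto R_{n-j,n-i}$. Both commute with $d$.

\subsection{Minors}

\begin{nota}\label{nota:Y}
Let $Y_n:=\ft[x_{k,r},y_{k,r}\mid1\le r\le k\le n]$, with $dx_{k,r}=y_{k,r}$ and $dy_{k,r}=0$. The generators $x_{k,r}$, $y_{k,r}$ have degrees $0$, $1$ respectively, and weight $\eps_{k-r}-\eps_k$. Set $x_{k,0}:=1$ and $y_{k,0}:=0$.

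Let $U$, $V$ be the upper triangular matrices with $x_{k,r}$, respectively $y_{k,r}$, in position $(k-r,k)$. Let $M$ be the matrix with columns
\[
U_0,V_0,U_1,V_1,\dots,U_n,V_n,
\]
in this order. The pair $U_k,V_k$ is the $k$th \emph{block} of $M$.
\end{nota}

For $S,T\subset[0,n]$ of the same cardinality, write $\Delta_{S,T}:=\det(R_{st})_{s\in S,t\in T}$.

\begin{lem}\label{lem:minors}\
\begin{enumerate}
\item The map $R\mapsto U^{-1}V$ embeds $X_n$ in $Y_n$ as a differential algebra, preserving degree and weight.
\item Under this embedding, $\Delta_{S,T}$ is the maximal minor of $M$ on the columns $U_k$, $k\notin S$, and $V_k$, $k\in T$. Every maximal minor of $M$ is of this form.
\item $d\Delta_{S,T}=\sum_{k\notin S\cup T}\Delta_{S\cup\{k\},T\cup\{k\}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $dU=V$ and $dV=0$, one has $d(U^{-1}V)=(U^{-1}V)^2$. The map has the retraction $U\mapsto1$, $V\mapsto R$, and visibly respects the gradings.

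Multiplying $M$ on the left by $U^{-1}$ preserves its maximal minors and replaces $(U,V)$ by $(1,R)$, which gives (2). For (3), $d$ acts on a maximal minor by replacing one column $U_k$ by $V_k$. The result is zero if $V_k$ is already present.
\end{proof}

\begin{defn}
An \emph{interval pair} is a pair $(S,T)$ of disjoint, non-empty sets of equal cardinality whose union is an interval.
\end{defn}

For an interval pair, each minor on the right of Lemma \ref{lem:minors}(3) has a zero row or column. So $\Delta_{S,T}$ is a cycle, with class $h_{S,T}$ of weight $\sum_{s\in S}\eps_s-\sum_{t\in T}\eps_t$.

\section{A filtration by strict polynomial functors}\label{sect:filt}

The aim of this section is Proposition \ref{prop:gr}, which plays the part taken in \cite{Pow} by the description of the subquotients of the polynomial filtration. The use of initial forms of standard monomials is classical (cf.\ \cite[Chapter 3]{Stu}). The point here is to choose a grading that is preserved by the differential.

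\subsection{Paths}

\begin{defn}\label{defn:chain}\
\begin{enumerate}
\item A (Motzkin) \emph{path} is a function $p:[-1,n]\to\nat$ such that $p(-1)=p(n)=0$ and $|p(k)-p(k-1)|\le1$ for $k\in[0,n]$. Its $k$th step is a \emph{rise}, a \emph{flat} or a \emph{fall} according as $p(k)-p(k-1)$ is $1$, $0$ or $-1$. The \emph{level} of this step is $p(k-1)$.
\item A \emph{chain} is a finite, possibly empty, sequence $P=(p_1\le\dots\le p_N)$ of non-zero paths, for the pointwise order.
\item For $r\ge1$, let $a_{k,r}(P)$ be the number of paths of $P$ whose $k$th step is a fall of level $r$, and $l_{k,r}(P)$ the number whose $k$th step is a flat of level $r$.
\item The chain $P$ is \emph{even} if $l_{k,r}(P)$ is even for all $k$ and all $r\ge1$.
\item The degree of $P$ is $\sum_{k,r}a_{k,r}(P)$, and its weight is $\sum_{j,k}\big(p_j(k)-p_j(k-1)\big)\eps_k$.
\end{enumerate}
\end{defn}

To sets $S$, $T$ of equal cardinality, associate the function
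\[
p(k):=|S\cap[0,k]|-|T\cap[0,k]|.
\]
It has rises at $S\setminus T$, falls at $T\setminus S$ and flats elsewhere. The flats at $S\cap T$ are said to be \emph{marked}.

If $k\in T$ and $p(k-1)\le0$, then $\Delta_{S,T}=0$. Indeed, the columns indexed by $T\cap[0,k]$ are supported on the rows indexed by the smaller set $S\cap[0,k-1]$. Call $(S,T)$ \emph{admissible} if this never occurs. Admissible pairs correspond bijectively to paths in which some of the flats of positive level are marked. The zero path corresponds to $\Delta_{\emptyset,\emptyset}=1$.

\begin{lem}\label{lem:parity_chain}
The degree of an even chain is congruent to its height modulo $2$.
\end{lem}

\begin{proof}
The height of $P$ is $\sum_{j,k}p_j(k)$. In each path there are as many rises from $r-1$ to $r$ as falls from $r$ to $r-1$. Summing the end points of all steps therefore gives
\[
\sum_{j,k}p_j(k)=\sum_{k,\,r\ge1}\big((2r-1)\,a_{k,r}(P)+r\,l_{k,r}(P)\big).\qedhere
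\]
\end{proof}

\subsection{Initial forms}

\begin{nota}
Give $Y_n$ a further grading, the \emph{order}, in which $x_{k,r}$ and $y_{k,r}$ have order $r^2$. For $0\ne z\in Y_n$, let $\ini(z)$ be its non-zero component of least order. For $1\le r\le k\le n$, set
\[
\delta_{k,r}:=x_{k,r}\,y_{k,r-1}+x_{k,r-1}\,y_{k,r}=d(x_{k,r}\,x_{k,r-1}).
\]
This is a non-zero cycle of degree $1$.
\end{nota}

The differential preserves the order. Hence the elements of $X_n$ all of whose terms have order at least $w$ form a subcomplex. These subcomplexes give a decreasing filtration, which is finite in each weight. The associated graded complex $\gr X_n$ identifies with the span in $Y_n$ of the initial forms of elements of $X_n$.

\begin{lem}\label{lem:initial}
For $(S,T)$ admissible, $\ini(\Delta_{S,T})$ is a product with one factor for each step of the associated path. If the $k$th step has level $r$, the factor is
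\[
1\ \text{(rise)},\qquad x_{k,r}\ \text{(unmarked flat)},\qquad y_{k,r}\ \text{(marked flat)},\qquad\delta_{k,r}\ \text{(fall)}.
\]
\end{lem}

\begin{proof}
Expand $\Delta_{S,T}$ as a maximal minor of $M$. A term assigns to each row $i$ one of the selected columns, lying in a block $k(i)$. If non-zero, the term has order $\sum_i(k(i)-i)^2$. By the rearrangement inequality, this sum is least exactly when $i\mapsto k(i)$ is non-decreasing.

There are $k+1-p(k)$ selected columns in the blocks $0,\dots,k$. A non-decreasing assignment thus gives the $k$th block the rows $i$ with
\[
k-p(k-1)\le i\le k-p(k).
\]
The sum of the corresponding terms is the product, over the blocks, of the resulting minors of size $0$, $1$ or $2$. These are the stated factors. They are non-zero by admissibility, so their product is the initial form.
\end{proof}

\subsection{The associated graded}

Order the sets of $n+1$ columns of $M$ by declaring $C\le C'$ if each initial segment of the columns contains at least as many elements of $C$ as of $C'$. The following is Hodge's straightening law (see \cite[Section 4]{BV}).

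\begin{prop}\label{prop:straight}
Any product of maximal minors of $M$ is a linear combination of \emph{standard} products, namely those whose sets of columns satisfy $C_1\le\dots\le C_N$.
\end{prop}

\begin{nota}
Let $K$ be the complex with basis $x,y$, of degrees $0,1$, and $dx=y$. For a chain $P$, consider the strict polynomial functor
\[
F_P:=\bigotimes_{k,\,r\ge1}\Big((\Lambda^2)^{\otimes a_{k,r}(P)}\otimes S^{l_{k,r}(P)}\Big).
\]
The differential of $K$ extends to $F_P(K)$ as a derivation. It is zero on the line $\Lambda^2(K)$.
\end{nota}

\begin{prop}\label{prop:gr}
There is an isomorphism of complexes
\[
\gr X_n\cong\bigoplus_PF_P(K),
\]
where $P$ ranges over the chains. The summand indexed by $P$ has the weight of $P$, and has as basis the elements
\begin{equation}\label{eqn:basis}
\prod_{k,\,r\ge1}\delta_{k,r}^{\,a_{k,r}(P)}\;x_{k,r}^{\,l_{k,r}(P)-m_{k,r}}\;y_{k,r}^{\,m_{k,r}},\qquad0\le m_{k,r}\le l_{k,r}(P).
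\end{equation}
\end{prop}

\begin{proof}
Each $R_{ij}$ is a maximal minor of $M$. By Proposition \ref{prop:straight}, $X_n$ is therefore spanned by the standard products of admissible minors other than $1$.

Consider such a product. Counting the selected columns up to $V_k$ shows that its paths form a chain $P$. Counting up to $U_k$ shows that, among the paths whose $k$th step is a flat of level $r$, the marked ones come last. The product is thus determined by $P$ and the numbers $m_{k,r}$ of marked flats. Conversely, for any $P$ and any $m_{k,r}\in[0,l_{k,r}(P)]$, this rule defines a product $\Delta(P,m)$ of admissible minors. Hence the $\Delta(P,m)$ span $X_n$. By Lemma \ref{lem:initial}, the initial form of $\Delta(P,m)$ is (\ref{eqn:basis}).

These initial forms are linearly independent. For fixed $P$ this is clear, because $Y_n$ is a domain. To separate different chains, set
\[
\lambda_r(k):=|\{j\mid p_j(k)\ge r\}|\qquad(r\ge1).
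\]
By Lemma \ref{lem:initial}, the element (\ref{eqn:basis}) is homogeneous in the pair of variables $x_{k,r},y_{k,r}$, of total exponent
\[
|\{j\mid p_j(k)\le r\le p_j(k-1)\}|=\lambda_r(k-1)-\lambda_{r+1}(k).
\]
As $\lambda_r(n)=0$, these exponents determine all the $\lambda_r(k)$, by descending induction on $k$. Since the paths of $P$ are totally ordered and non-zero, the $\lambda_r(k)$ determine $P$. This proves the independence.

It follows that the $\Delta(P,m)$ form a basis of $X_n$, and that their initial forms are a basis of $\gr X_n$. Finally, the $\delta_{k,r}$ are cycles of degree $1$. So, for fixed $P$, the elements (\ref{eqn:basis}) span a subcomplex isomorphic to $F_P(K)$.
\end{proof}

\section{The additive structure}\label{sect:additive}

In characteristic $2$, the algebra $S^*(L)$ is filtered by modules over its subalgebra of squares, with subquotients $\Lambda^j(L)\otimes S^*(L)^{(1)}$, where $^{(1)}$ is the Frobenius twist. Iterating this gives the subquotients of the polynomial filtration described in \cite[Section 5]{Pow}. One step suffices to calculate the homology of $F_P(K)$.

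\begin{lem}\label{lem:SK}
The homology of $S^l(K)$ is zero for $l$ odd. For $l$ even, it has basis the class of $x^l$.
\end{lem}

\begin{proof}
Over $S^*(K)^{(1)}=\ft[x^2,y^2]$, the algebra $S^*(K)$ is free on $1$, $\{x,y\}$ and $xy$, corresponding to $\Lambda^0$, $\Lambda^1$ and $\Lambda^2$. The differential is linear over the squares, with $dx=y$ and $d(xy)=y^2$.
\end{proof}

For an even chain $P$, let $\xi_P$ be the element (\ref{eqn:basis}) with all $m_{k,r}=0$. It has the degree and the weight of $P$.

\begin{thm}\label{thm:basis}\
\begin{enumerate}
\item The degree and the height of a non-zero homogeneous class of $H(X_n)$ have the same parity.
\item For each even chain $P$, there is a cycle $z_P\in X_n$, of the degree and weight of $P$, with $\ini(z_P)=\xi_P$. For any choice of such cycles, their classes form a basis of $H(X_n)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:gr}, Lemma \ref{lem:SK} and the K\"unneth theorem, the classes of the $\xi_P$, for $P$ even, form a basis of $H(\gr X_n)$.

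Consider the spectral sequence of the filtration in a fixed weight. By Lemma \ref{lem:parity_chain}, the page $H(\gr X_n)$ is concentrated in degrees of the parity of the height. All differentials raise the degree by one, so they vanish. The filtration is finite in each weight, hence $\gr H(X_n)\cong H(\gr X_n)$. This gives both statements.
\end{proof}

\begin{exam}
For $n=2$, the non-zero paths have $(p(0),p(1))$ equal to $(1,0)$, $(0,1)$ or $(1,1)$. The first two are incomparable, and the third occurs in an even chain an even number of times. This recovers the monomial basis of $H(X_2)=\ft[h_0,h_1,b_{02}]/(h_0h_1)$.
\end{exam}

\begin{cor}\label{cor:reduced}
The algebra $H(X_n)$ has no non-zero nilpotent elements.
\end{cor}

\begin{proof}
For an even chain $P$, let $2P$ be the even chain obtained by repeating each path twice. Then $\ini(z_P^2)=\xi_P^2=\xi_{2P}$, and $P\mapsto2P$ is injective. By Theorem \ref{thm:basis}, the classes $[z_P]^2$ are part of a basis. Squaring is additive, so it is injective on $H(X_n)$.
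\end{proof}

\begin{cor}\label{cor:functions}
Let $Z_n$ be the set of strictly upper triangular matrices of size $n+1$ over $\overline{\mathbb{F}}_2$ that have square zero. Evaluation of cycles embeds $H(X_n)$ in the ring of functions on $Z_n$.
\end{cor}

\begin{proof}
The set $Z_n$ is the zero locus of the elements $dR_{ij}$, and the ideal that they generate contains all boundaries. So evaluation is well defined.

If a cycle $z$ vanishes on $Z_n$, the Nullstellensatz gives $z^N=\sum g_{ij}\,dR_{ij}$ for some $N\ge1$ and $g_{ij}\in X_n$. Then
\[
z^{2N}=d\Big(\sum g_{ij}^2\,R_{ij}\,dR_{ij}\Big),
\]
so $[z]=0$ by Corollary \ref{cor:reduced}.
\end{proof}

\begin{exam}
On $Z_3$, one has $R_{01}R_{12}=0$ and $R_{01}R_{13}=R_{02}R_{23}$. Hence
\[
R_{01}(R_{02}R_{13}+R_{03}R_{12})=R_{23}R_{02}^2
\]
as functions, which is the familiar relation $h_0\,h_0(1)=h_2\,b_{02}$.
\end{exam}

\begin{rem}\label{rem:diamond}
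The classes $h_{S,T}$ correspond to single paths with no flats of positive level, and the $b_{ij}$ to doubled paths. Even chains need not be unions of these. For $n=5$, the paths with values $(1,1,0,1,1)$ and $(1,1,2,1,1)$ on $[0,4]$ form an even chain, although neither is even alone. A further argument is therefore needed for Theorem \ref{THM:gen}.
\end{rem}

\section{Reflections}\label{sect:reflect}

In this section, an index $i$ with $0\le i<n$ is fixed and $h:=R_{i,i+1}$.

\subsection{Exchanging two indices}

\begin{nota}
Let $\Xb:=X_n/(h)$, with differential $\db$, and let $\pi:H(X_n)\to H(\Xb)$ be the induced map. As an algebra, $X_n=\Xb[h]$. Define:
\begin{enumerate}
\item $\sigma$, the involution of $\Xb$ that exchanges the indices $i$ and $i+1$;
\item $e$, the derivation of $\Xb$ with $eR_{a,i+1}=R_{a,i}$ for $a<i$ and $eR_{i,c}=R_{i+1,c}$ for $c>i+1$, and which is zero on the other generators;
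\item $f:=\sigma e\sigma$.
\end{enumerate}
\end{nota}

These operators preserve the degree. On elements of weight $\nu$, the operator $\sigma$ lowers the height by $\nu_i-\nu_{i+1}$, whereas $e$ lowers it by one and $f$ raises it by one.

\begin{lem}\label{lem:reflect}\
\begin{enumerate}
\item On $\Xb[h]$, one has $d=\db+he$. The operators $\sigma$, $e$, $f$ commute with $\db$.
\item On elements of weight $\nu$, the operator $ef+fe$ is multiplication by $\nu_i-\nu_{i+1}$.
\item The kernel of $\pi$ is $hH(X_n)$, and $e\pi=0$.
\item A homogeneous class of $H(\Xb)$ whose degree and height have the same parity lies in the image of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
The formula for $d$ holds on generators, and the coefficient of $h$ in $d^2=0$ gives $\db e=e\db$. The involution $\sigma$ conjugates the image $\overline{R}$ of the matrix $R$ by a permutation matrix, so it respects the equation $\db\,\overline{R}=\overline{R}^2$. This proves (1).

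The derivation $ef+fe$ fixes each generator of $\Xb$ that has an index in $\{i,i+1\}$, and kills the others. This proves (2).

The sequence of complexes
\[
0\to X_n\stackrel{h}{\to}X_n\to\Xb\to0
\]
is exact, which identifies the kernel of $\pi$. If $z_0+hz_1+\cdots$ is a cycle, with $z_j\in\Xb$, then $ez_0=\db z_1$. Hence $e\pi=0$.

Finally, the connecting map $H(\Xb)\to H(X_n)$ preserves the degree and lowers the height by one. By Theorem \ref{thm:basis}, it vanishes on the classes in (4).
\end{proof}

\subsection{The polynomial filtration of $S^2$}

The polynomial filtration of $S^2$ is the short exact sequence
\begin{equation}\label{eqn:S2}
0\to(S^1)^{(1)}\to S^2\to\Lambda^2\to0.
\end{equation}
The next proof shows that its two ends contribute to homology in opposite parities.

\begin{prop}\label{prop:S2}
Let $i\ge1$. Any class of $H(X_i)$ of weight $\nu$ with $\nu_i=-2$ can be written
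\[
\sum_{a<i}z_a\,b_{a,i},\qquad z_a\in H(X_{i-1}).
\]
\end{prop}

\begin{proof}
Let $L$ be the span of the $R_{a,i}$, $a<i$. The part of $X_i$ with $\nu_i=-2$ is the complex $C=X_{i-1}\otimes S^2(L)$. Sequence (\ref{eqn:S2}) gives the subcomplex $C'=\bigoplus_aX_{i-1}R_{a,i}^2$, which is a sum of copies of $X_{i-1}$, and the quotient $C''=X_{i-1}\otimes\Lambda^2(L)$. It suffices to show that $H(C)\to H(C'')$ is zero.

Take $n=i+1$, and let $D\subset X_{i+1}$ be the part with $\nu_i=\nu_{i+1}=-1$. Then $D=D_0\oplus hC$, where $D_0\cong X_{i-1}\otimes L\otimes L$ is spanned over $X_{i-1}$ by the products $R_{a,i}R_{a',i+1}$ with $a,a'<i$. By Lemma \ref{lem:reflect}(1), $D$ is the mapping cone of $e:(D_0,\db)\to C$.

The map $e$ is induced by the product $L\otimes L\to S^2(L)$, so it is surjective. Hence the inclusion $\ker e\subset D$ is a quasi-isomorphism. The map $f:C\to D_0$ is induced by the coproduct $S^2(L)\to L\otimes L$, so it has kernel $C'$ and image $\ker e$. Thus $f$ induces an isomorphism
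\[
H(C'')\cong H(D)
\]
that preserves the degree and raises the height by one.

By Theorem \ref{thm:basis} for $X_{i+1}$, degree and height therefore have opposite parities on $H(C'')$. By the same theorem for $X_i$, they have the same parity on $H(C)$. The result follows.
\end{proof}

\section{May's conjecture}\label{sect:gen}

This section combines the reflections with an induction on the height.

\begin{nota}
Let $A_n\subset H(X_n)$ be the subalgebra generated by all the $b_{a,c}$ and by the $h_{S,T}$ for all interval pairs $(S,T)$ in $[0,n]$.
\end{nota}

Translation and reversal of indices take these generators to generators of the same kind.

\subsection{Stability under reflections}

\begin{lem}\label{lem:stable}
Suppose that $A_m=H(X_m)$ for all $m<n$. Fix $0\le i<n$, and let $z\in A_n$ have weight $\mu$.
\begin{enumerate}
\item If $\mu_i-\mu_{i+1}$ is even, then $\sigma\pi(z)\in\pi(A_n)$.
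\item If $\mu_i-\mu_{i+1}$ is odd, then $e\sigma\pi(z)\in\pi(A_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat a product of non-zero generators. Call a generator even or odd according to the parity of $\mu_i-\mu_{i+1}$ for its own weight $\mu$. The odd generators are the $h_{S,T}$ for which the interval $S\cup T$ ends at $i$ or starts at $i+1$.

Since $\sigma\pi$ is multiplicative, (1) reduces to the cases of an even generator and of a product of two odd generators.
\begin{itemize}
\item The involution $\sigma$ permutes the classes $\pi(b_{a,c})$. If $h_{S,T}$ is even, then $S\cup T$ contains both or neither of $i$, $i+1$. So $(\sigma S,\sigma T)$ is an interval pair, and $\sigma\pi(h_{S,T})=\pi(h_{\sigma S,\sigma T})$.
\item If $S\cup T$ ends at $i$ and $S'\cup T'$ starts at $i+1$, then $h_{S,T}h_{S',T'}=h_{S\cup S',T\cup T'}$, because the matrix is block triangular. This is an even generator.
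\item If both intervals end at $i$, the product comes from $H(X_i)$ and its weight has $i$th coefficient $-2$. By Proposition \ref{prop:S2}, it equals $\sum_{a<i}z_ab_{a,i}$ with $z_a\in H(X_{i-1})$. The $z_a$ lie in $A_n$ by hypothesis, and they do not involve the indices $i$, $i+1$. So $\sigma\pi$ sends the product to
\[
\pi\Big(\sum_{a<i}z_a\,b_{a,i+1}\Big)\in\pi(A_n).
\]
\item If both intervals start at $i+1$, the same argument applies after reversal. The product equals $\sum_{c>i+1}z_cb_{i+1,c}$ with $z_c\in H(X_{[i+2,n]})$, and is sent to $\pi(\sum_cz_cb_{i,c})$.
\end{itemize}

For (2), write $z=z'g$, with $g$ an odd generator and $z'$ as in (1). If the interval of $g$ ends at $i$, the minor representing $g$ is linear in the $R_{a,i}$, with coefficients in $X_{i-1}$. If it starts at $i+1$, the minor is linear in the $R_{i+1,c}$, with coefficients in $X_{[i+2,n]}$. In both cases, $e\sigma\pi(g)=\pi(g)$.

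By (1), $\sigma\pi(z')$ lies in $\pi(A_n)$, so it is killed by the derivation $e$, by Lemma \ref{lem:reflect}(3). Therefore
\[
e\sigma\pi(z)=\sigma\pi(z')\cdot\pi(g)\in\pi(A_n).\qedhere
\]
\end{proof}

\subsection{Generators}

\begin{prop}\label{prop:generate}
For all $n\in\nat$, $A_n=H(X_n)$.
\end{prop}

\begin{proof}
The proof is by induction on $n$, the case $n=0$ being clear, and then on the height. Let $z\in H(X_n)$ be a non-zero homogeneous class of weight $\nu\ne0$. The first non-zero coefficient of $\nu$ is positive and the last is negative. So there is an index $i<n$ such that
\[
c:=\nu_i-\nu_{i+1}>0.
\]
Apply Section \ref{sect:reflect} with this $i$, and set
\[
\tau:=\begin{cases}\sigma&c\text{ even},\\ e\sigma&c\text{ odd}.\end{cases}
\]

The class $\tau\pi(z)$ has the degree of $z$. Its height is smaller than that of $z$ by $c$ or $c+1$, whichever is even. By Theorem \ref{thm:basis} and Lemma \ref{lem:reflect}(4), $\tau\pi(z)=\pi(z')$ for a homogeneous class $z'$ of this smaller height. By induction, $z'\in A_n$. The weight $\mu$ of $z'$ satisfies $\mu_i-\mu_{i+1}\equiv c\bmod2$, so Lemma \ref{lem:stable} gives
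\[
\tau^2\pi(z)=\tau\pi(z')\in\pi(A_n).
\]

Now $\tau^2\pi(z)=\pi(z)$. For $c$ even, this is because $\sigma$ is an involution. For $c$ odd, Lemma \ref{lem:reflect}(2) and (3) give
\[
\tau^2\pi(z)=ef\pi(z)=(1+fe)\pi(z)=\pi(z).
\]

Hence $\pi(z)\in\pi(A_n)$. By Lemma \ref{lem:reflect}(3), $z\in A_n+hz''$ for a class $z''$ of height $\hgt(\nu)-1$. By induction $z''\in A_n$, and $h$ represents the generator $h_{\{i\},\{i+1\}}$. Thus $z\in A_n$.
\end{proof}

\begin{thm}\label{thm:gen}
The classes $b_{ij}$ with $j-i\ge2$ and the classes $h_{S,T}$ with $(S,T)$ irreducible form a basis of the indecomposables of $H(X)$.
\end{thm}

\begin{proof}
An interval pair with non-zero minor is admissible. It is irreducible exactly when its path does not return to zero before the end of the interval. Cutting the path at its returns to zero writes $h_{S,T}$ as a product of irreducible classes, since the matrix is block triangular. Moreover, $b_{i,i+1}=h_{\{i\},\{i+1\}}^2$. So the stated classes generate, by Proposition \ref{prop:generate}.

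They have distinct weights, so it remains to show that each is non-zero and indecomposable. Set $\|\nu\|:=\frac12\sum_k|\nu_k|$. A monomial of weight $\nu$ has degree at least $\|\nu\|$, and each of the stated classes has degree equal to the norm of its weight. There are no non-zero boundaries in that degree and weight. The representing cycles are non-zero, by Lemma \ref{lem:initial} in the case of the minors. Hence the classes are non-zero.

Suppose that a product of at least two of the stated classes has the degree and the weight of one of them. Then equality holds in the triangle inequality for $\|\cdot\|$, so there is no cancellation between the weights of the factors.

In the case of $b_{ij}$, both factors have degree one and weight $\eps_i-\eps_j$, which forces $j=i+1$. In the case of $h_{S,T}$, the coefficients of the weight are $0$ and $\pm1$. The factors are thus classes $h_{S',T'}$ whose intervals partition $S\cup T$, and the path of $(S,T)$ returns to zero early. Both conclusions contradict the hypotheses.
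\end{proof}

\begin{thebibliography}{May66}

\bibitem[BV88]{BV}
W.~Bruns and U.~Vetter, \emph{Determinantal rings}, Lecture Notes in Mathematics, vol.~1327, Springer, 1988.

\bibitem[Dem76]{Dem}
M.~Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. \textbf{33} (1976), 271--272.

\bibitem[Lin20]{Lin}
W.~Lin, \emph{On the May spectral sequence at the prime 2}, arXiv preprint, 2020.

\bibitem[May64]{May64}
J.~P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras; application to the Steenrod algebra}, Ph.D. thesis, Princeton University, 1964.

\bibitem[May66]{May66}
J.~P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras}, J. Algebra \textbf{3} (1966), 123--146.

\bibitem[Pow18]{Pow}
G.~Powell, \emph{Symmetric powers, Steenrod operations and representation stability}, arXiv preprint, 2018.

\bibitem[Rav86]{Rav}
D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

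\bibitem[Stu93]{Stu}
B.~Sturmfels, \emph{Algorithms in invariant theory}, Springer, 1993.

\bibitem[Tan70]{Tan}
M.~C. Tangora, \emph{On the cohomology of the Steenrod algebra}, Math. Z. \textbf{116} (1970), 18--64.

\end{thebibliography}

\end{document}
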